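\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,hyperref}
\def\pt{/\!/}
\newcommand{\T}{\mathbb{T}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\kk}{\mathfrak{k}}
\newcommand{\BB}{\mathcal{B}}
\newcommand{\DD}{\mathcal{D}}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\tr}{tr}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{assumption}{Assumption}
\numberwithin{equation}{section}

\begin{document}
\title[Pathwise Makeenko--Migdal equations]{A Pathwise Approach to the Makeenko--Migdal Equations, with or without a Higgs Field}
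\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Makeenko--Migdal equation at a crossing of Wilson loops was proved by L\'evy (2011) for the Yang--Mills measure on the plane, and Driver (2017) derived it by integration by parts in the functional integral. In the continuum it has been known as an identity between expectations in the pure gauge theory. We show that it holds almost surely. The area derivatives of a Wilson functional exist as random distributions in the position of the crossing, and their alternating sum is the usual splitting term. This is true for every random connection which, in some gauge, is a Gaussian free field plus a $C^\beta$ remainder with $\beta>1/2$, however the remainder depends on the free field. The equation can fail when $\beta=1/2$. As a consequence we obtain a continuum Makeenko--Migdal equation for the two dimensional non-Abelian Yang--Mills--Higgs measure.
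\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Fix a compact connected group $K$ of unitary matrices and an $\Ad_K$-invariant inner product on its Lie algebra $\kk$. A sum over $\xi$ always runs over an orthonormal basis of $\kk$. If $A$ is a $\kk$-valued one form on a surface and $\gamma$ is a path indexed by $[0,1]$, then \textbf{parallel translation} along $\gamma$ is $\pt^A(\gamma):=h_1$, where
\begin{equation}\label{e.ode}
dh_s=-dX_s\,h_s,\qquad h_0=I,\qquad X_s:=\int_{\gamma|_{[0,s]}}A.
\end{equation}
A \textbf{Wilson functional} is a gauge invariant function $U$ of the parallel translations along the edges of a graph.

Suppose that four edges $e_1,\dots,e_4$ leave a vertex in counter-clockwise order, and that $U$ depends on them only through $\pt(e_1)\pt(e_3)^{-1}$ and $\pt(e_2)\pt(e_4)^{-1}$. We call this a \textbf{simple crossing}. Let $t_i$ be the area of the face between $e_i$ and $e_{i+1}$. Under the Yang--Mills measure, whose formal density is $\exp(-\frac12\|F^A\|^2)$, the Makeenko--Migdal equation is
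\begin{equation}\label{e.MM}
-\Big(\frac{\partial}{\partial t_1}-\frac{\partial}{\partial t_2}+\frac{\partial}{\partial t_3}-\frac{\partial}{\partial t_4}\Big)\E[U]=\E\big[\nabla^{e_1}\cdot\nabla^{e_2}U\big].
\end{equation}
The gradients are defined in Notation \ref{n.graph}. In the basic example $K=U(N)$ has the inner product $N\operatorname{Tr}(\xi^*\xi')$ and $U$ is the normalized trace of a loop. Then $\nabla^{e_1}\cdot\nabla^{e_2}U$ is, up to a sign fixed by the labels, the product of the normalized traces of the two loops obtained by splitting at the crossing.

Equation (\ref{e.MM}) originates with Makeenko and Migdal \cite{MM} and Kazakov and Kostov \cite{KK}. It was first proved, on the plane, by L\'evy \cite{Levy}. Further proofs are in \cite{Dahl,DHK,PPSY,SSZ1,Levy26}, and the extension to compact surfaces is due to Driver, Gabriel, Hall and Kemp \cite{DGHK}. The work closest to ours is that of Driver \cite{Driver}. He obtains Eq. (\ref{e.MM}), which is his Theorem 2.21, from an integration by parts formula for white noise and an expansion of parallel translation around small loops, which are his Theorems 2.23 and 2.27.

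These results concern expectations in the pure gauge theory, which is exactly solvable. For the Yang--Mills--Higgs model, Shen, Smith and Zhu \cite{SSZ2} found loop equations on the lattice. They point out that no continuum equations are known once a Higgs field is present, even in two dimensions, and they ask how such equations should be formulated. Since then, Bringmann, Cao, Hairer and Zhao \cite{BCHZ} have constructed the non-Abelian Yang--Mills--Higgs measure on the torus as the invariant measure of its Langevin dynamics.

Our aim is to remove the expectations from Eq. (\ref{e.MM}). Translate the graph so that the crossing is at $z$. Push $e_j$ across a small region next to $z$, and divide the resulting change of $U$ by the signed area of the region. For fixed $z$ this quotient typically diverges. We show that it converges as a random distribution in $z$, to a limit $\DD_jU$ which does not depend on the shape of the region, and that
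\begin{equation}\label{e.pMM}
\DD_2U+\DD_4U=\nabla^{e_1}\cdot\nabla^{e_2}U\qquad\text{almost surely.}
\end{equation}
For the planar Yang--Mills measure, the expectation of Eq. (\ref{e.pMM}) is Eq. (\ref{e.MM}). The proof uses only the behavior of the field at short distances, so it also applies to the Yang--Mills--Higgs measure, for every group, representation and value of the couplings. No Higgs term appears at the crossing.

The Yang--Mills--Higgs result has two limits. First, the almost sure equation and the equation for conditional expectations given the translation invariant events need no further hypothesis, but for ordinary expectations we assume a moment bound. Second, we treat the equation at a vertex. We do not treat open Wilson lines, or the variation of the area derivative along an edge, where the Higgs current should enter.

\subsection{Guide to the reader}

The results are stated in Section \ref{s.2}.
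\begin{enumerate}
\item Theorem \ref{t.main} constructs the area derivatives and proves Eq. (\ref{e.pMM}), together with its analogue at a vertex of any degree.
\item Corollaries \ref{c.YM} and \ref{c.YMH} apply this to the Yang--Mills and Yang--Mills--Higgs measures.
\item Proposition \ref{p.sharp} shows that the regularity threshold and the limiting rate $\varepsilon^{1/2}$ cannot be improved.
\item Theorems \ref{t.ibp} and \ref{t.loop} are pathwise counterparts of the two steps in \cite{Driver}. Theorem \ref{t.main} is deduced from them in Section \ref{s.2.3}.
\end{enumerate}
Section \ref{s.3} is an informal explanation. Theorems \ref{t.ibp} and \ref{t.loop} are proved in Sections \ref{s.4} and \ref{s.5}, and the examples are treated in Section \ref{s.6}. Appendix \ref{s.A} collects standard facts about Eq. (\ref{e.ode}).

\section{Stochastic setting and statement of the theorems}\label{s.2}

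\subsection{The stochastic setting}

We work on $\T=\R^2/\Z^2$. Let $\{u_m\}_{m\ge1}$ be the real $L^2$-orthonormal basis of $\kk$-valued one forms made of multiples of $\cos(2\pi k\cdot x)\xi\,dx_\mu$ and $\sin(2\pi k\cdot x)\xi\,dx_\mu$. We list it by increasing size of the frequency $k_m$, so that $\lambda_m:=1+|k_m|\asymp\sqrt m$. The \textbf{free field} is
\[
\Psi:=\sum_{m:\,k_m\neq0}\frac{g_m}{2\pi|k_m|}\,u_m,
\]
where the $g_m$ are independent standard normal variables. Its components have covariance $G=(-\Delta)^{-1}$, and $f:=\curl\Psi=\partial_1\Psi_2-\partial_2\Psi_1$ is a $\kk$-valued white noise with its mean removed.

An \textbf{arc} is a smooth embedding $\gamma:[0,1]\to\R^2$, which we also view in $\T$. It is a \textbf{$\Lambda$-arc} if $\Lambda^{-1}|s-s'|\le|\gamma(s)-\gamma(s')|\le\Lambda|s-s'|$. A \textbf{random connection} is a random distributional one form whose line integrals along the translates $z+\gamma$ of any arc are defined, are measurable in $z$, and have finite $p$-variation for some $p<2$. As in \cite{Chev,CCHS2}, Eq. (\ref{e.ode}) is then solved in Young's sense. Two connections are \textbf{gauge equivalent} if their parallel translations are related by $\pt(\gamma)\mapsto g(\gamma(1))^{-1}\pt(\gamma)g(\gamma(0))$ for some $g:\T\to K$. Lemma \ref{l.line} shows that $\Psi$ is a random connection.

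\begin{definition}[Class $\beta$]\label{d.class}
A random connection $A$ is of \textbf{class $\beta$} if there is a function $\pi(M)\to0$, as $M\to\infty$, with the following property. For each $M\geq1$, $A$ can be coupled with a free field $\Psi$ and a random one form $R$ with $\|R\|_{C^\beta}\le M$, so that $A$ is gauge equivalent to $\Psi+R$ outside an event of probability at most $\pi(M)$. It is \textbf{strongly of class $\beta$} if $\pi(M)=O(M^{-p})$ for every $p$.
\end{definition}

Nothing is assumed about the joint law of $\Psi$ and $R$. For example, $\Psi+R$ is of class $\beta$ whenever $R\in C^\beta$ almost surely, and strongly so if $\|R\|_{C^\beta}$ has moments of all orders.

\begin{notation}\label{n.graph}
Let $\G$ be a finite collection of arcs, and let $U$ be a smooth scalar function on $K^\G$ which is invariant under $\omega(e)\mapsto g(e(1))^{-1}\omega(e)g(e(0))$ for all $g:\T\to K$. Let $\nabla^e_\xi$ be the derivative at $t=0$ when $\omega(e)$ is replaced by $\omega(e)\exp(t\xi)$, and put $\nabla^e\cdot\nabla^{e'}:=\sum_\xi\nabla^e_\xi\nabla^{e'}_\xi$. For $z\in\T$ let
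\[
\omega_z:=\{\pt^A(z+e)\}_{e\in\G}.
\]
A function on $K^\G$ is regarded as a random function of $z$ by evaluating it at $\omega_z$.
\end{notation}

In the proofs of the three theorems we take $U$ real, which is no restriction.

\begin{assumption}\label{a.1}
The point $0\in\T$ is the initial point of arcs $e_1,\dots,e_n\in\G$, $n\ge2$, which have distinct tangent directions there and are listed counter-clockwise. No arc of $\G$ visits $0$ otherwise.
\end{assumption}

The arcs may intersect in any way away from $0$. They cut a small disc about $0$ into sectors $S_1,\dots,S_n$, with $S_i$ between $e_i$ and $e_{i+1}$ (indices modulo $n$). We write $\nabla^i$ for $\nabla^{e_i}$. Call $J\subset\{1,\dots,n\}$ \textbf{balanced} if $\sum_{j\in J}\nabla^j_\xi U=0$ for all $\xi$. The full set is balanced by gauge invariance, and $\{2,4\}$ is balanced at a simple crossing. Since $\nabla^i_\xi$ and $\nabla^j_\xi$ commute,
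\begin{equation}\label{e.bal}
\sum_{j\in J}\nabla^i\cdot\nabla^jU=\sum_{j\in J}\nabla^j\cdot\nabla^iU=0\qquad\text{for all $i$ and all balanced $J$.}
\end{equation}

\begin{definition}[Probes]
Fix $\Lambda\geq1$ and let $\varepsilon>0$ be small. An \textbf{$\varepsilon$-probe} is a simple loop $\ell$ based at $0$ such that
\begin{enumerate}
\item $\varepsilon^{-1}\ell$ consists of at most $\Lambda$ $\Lambda$-arcs, traversed in equal times;
\item the enclosed region $Q_\ell$ has area $|Q_\ell|\ge\varepsilon^2/\Lambda$ and lies in one sector $S_{r(\ell)}$, $1\le r(\ell)\le n$.
\end{enumerate}
Its signed area $a(\ell)=\pm|Q_\ell|$ is positive when $\ell$ runs counter-clockwise. The probe \textbf{pushes} $e_j$ if $Q_\ell\subset S_{j-1}$ and $a(\ell)>0$, or if $Q_\ell\subset S_j$ and $a(\ell)<0$. For any probe and any $j$, let $\omega_z^{j,\ell}$ be $\omega_z$ with $\omega_z(e_j)$ replaced by $\omega_z(e_j)\pt^A(z+\ell)$, and put
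\[
\delta_j^\ell U(z):=\frac{U(\omega_z^{j,\ell})-U(\omega_z)}{a(\ell)}.
\]
\end{definition}

This quotient depends only on the gauge orbit of $A$. If $\ell$ pushes $e_j$ and returns to $0$ along $e_j$, then $\omega_z^{j,\ell}$ comes from deforming $e_j$ across $Q_\ell$. The deformation adds $a(\ell)$ to the area of $S_j$ and subtracts it from that of $S_{j-1}$. Thus $\delta_j^\ell$ is a difference quotient for $\partial/\partial t_j-\partial/\partial t_{j-1}$.

\subsection{Statement of the theorems}

\begin{theorem}[Pathwise Makeenko--Migdal equations]\label{t.main}
Let $\frac12<\beta<1$, let $A$ be of class $\beta$, and let $0<\theta<\beta-\frac12$. There are random elements $\DD_1U,\dots,\DD_nU$ of $H^{-3}(\T)$, determined by the gauge orbit of $A$, with the following properties.
\begin{enumerate}
\item If $\ell_m$ are $\varepsilon_m$-probes pushing $e_j$, and $\sum_m\varepsilon_m^c<\infty$ for some $c>0$, then almost surely
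\[
\|\delta_j^{\ell_m}U-\DD_jU\|_{H^{-3}}=O(\varepsilon_m^\theta).
\]
\item If $J$ is balanced, then almost surely, as distributions on $\T$,
\begin{equation}\label{e.main}
\sum_{j\in J}\DD_jU=\sum_{j\in J}\ \sum_{i<j,\ i\notin J}\nabla^i\cdot\nabla^jU.
\end{equation}
In particular Eq. (\ref{e.pMM}) holds at a simple crossing.
\item If $A$ is strongly of class $\beta$, then for every $p<\infty$ and every $\varepsilon$-probe $\ell$ pushing $e_j$,
\[
\|\delta_j^\ell U-\DD_jU\|_{L^p(\mathbb P;H^{-3})}\le C_p\,\varepsilon^\theta.
\]
\end{enumerate}
\end{theorem}

The use of a partial gauge invariance to obtain a local identity is due to L\'evy \cite[Section 6]{Levy}. What is new here is the existence of the $\DD_jU$, the absence of expectations, and the class of fields.

\begin{corollary}[Yang--Mills]\label{c.YM}
For the Yang--Mills measure on the trivial bundle over $\T$, all of Theorem \ref{t.main} holds for every $\theta<\frac12$. The same is true for the Yang--Mills measure on $\R^2$, with $H^{-3}_{\mathrm{loc}}(\R^2)$ in place of $H^{-3}(\T)$. For an embedded planar graph, the expectation of Eq. (\ref{e.pMM}) is Eq. (\ref{e.MM}).
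\end{corollary}

Let $\mu_{\mathrm{YMH}}$ be the Yang--Mills--Higgs measure of \cite{BCHZ}. It is a measure on gauge orbits of pairs $(A,\Phi)\in C^{-\kappa_0}$, for a small $\kappa_0>0$. The Higgs field $\Phi$ takes values in any orthogonal representation of $K$ and has a quartic potential with any invariant mass term. We rescale the torus to $\T$ and normalize the inner product on $\kk$ so that the gauge part of the formal density is $\exp(-\frac12\|F^A\|^2)$; see Section \ref{s.YMH}.

\begin{corollary}[Yang--Mills--Higgs]\label{c.YMH}
Under $\mu_{\mathrm{YMH}}$ the connection is of class $\beta$ for every $\beta\in(\frac12,1)$, so that items (1) and (2) of Theorem \ref{t.main} hold. In particular, consider a simple crossing and sequences of probes $\ell_m,\ell'_m$ as in item (1), pushing $e_2$ and $e_4$ respectively. If $\mathcal I$ is the $\sigma$-algebra of translation invariant events, then almost surely
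\begin{equation}\label{e.YMH}
\lim_{m\to\infty}\E\big[\delta_2^{\ell_m}U(0)+\delta_4^{\ell'_m}U(0)\,\big|\,\mathcal I\big]=\E\big[(\nabla^1\cdot\nabla^2U)(\omega_0)\,\big|\,\mathcal I\big].
\end{equation}
Suppose in addition that the infimum of $\|(A,\Phi)\|_{C^{-\kappa_0}}$ over the gauge orbit has moments of all orders. Then item (3) holds too, and Eq. (\ref{e.YMH}) holds without the conditioning.
\end{corollary}

\begin{proposition}[Sharpness]\label{p.sharp}
Let $K=U(1)$. There are a simple crossing and $\varepsilon$-probes $\ell,\ell'$, pushing $e_2,e_4$, for which the defect
\[
\mathcal E_\varepsilon:=\int_\T\big(\delta_2^\ell U+\delta_4^{\ell'}U-\nabla^1\cdot\nabla^2U\big)\,dz
\]
behaves as follows.
\begin{enumerate}
\item For $A=\Psi+R$ with a suitable non-random $R\in C^{1/2}$, $\liminf_{\varepsilon\to0}|\E\mathcal E_\varepsilon|>0$.
\item For $A=\Psi$, $\liminf_{\varepsilon\to0}\varepsilon^{-1/2}\|\mathcal E_\varepsilon\|_{L^2(\mathbb P)}>0$.
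\end{enumerate}
\end{proposition}

The two theorems behind Theorem \ref{t.main} concern $A=\Psi+R$ for all $R$ at once.

\begin{notation}\label{n.approx}
Let $\ell,\ell'$ be $\varepsilon$-probes and let $\varphi$ be a real function with $\|\varphi\|_{C^1(\T)}\le1$. An event is \textbf{overwhelming} if its complement has probability $O(\varepsilon^p)$ for every $p$, uniformly in $\ell,\ell',\varphi$. For quantities $F,F'$ depending on $A$, we write $F\approx F'$ if for each $\theta\in(0,\beta-\frac12)$ there is $\kappa>0$ such that, on an overwhelming event,
\[
|F(\Psi+R)-F'(\Psi+R)|\le\varepsilon^\theta\qquad\text{for all $R$ with }\|R\|_{C^\beta}\le\varepsilon^{-\kappa}.
\]
We also put $f_\ell(z):=f(z+Q_\ell)/|Q_\ell|$ and $V_j:=\sum_\xi(\nabla^j_\xi U)\xi$.
\end{notation}

\begin{theorem}[Pathwise integration by parts]\label{t.ibp}
For every $j$,
\[
\int_\T\varphi\,\langle V_j,f_\ell-f_{\ell'}\rangle\,dz\approx-\sum_{i=1}^n\big(1_{i\le r(\ell)}-1_{i\le r(\ell')}\big)\int_\T\varphi\,\nabla^i\cdot\nabla^jU\,dz.
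\]
\end{theorem}

\begin{theorem}[Loop expansion]\label{t.loop}
Let $P_j^\ell:=\delta_j^\ell U+\langle V_j,f_\ell\rangle-\frac12\sgn a(\ell)\,\nabla^j\cdot\nabla^jU$. For every $j$ and every balanced $J$,
\[
\int_\T\varphi P_j^\ell\,dz\approx\int_\T\varphi P_j^{\ell'}\,dz\qquad\text{and}\qquad\sum_{j\in J}\int_\T\varphi P_j^\ell\,dz\approx0.
\]
\end{theorem}

\subsection{Proof of Theorem \ref{t.main}}\label{s.2.3}

For any probe define the gauge invariant function
\[
T_j^\ell:=\delta_j^\ell U-\sum_{i\le r(\ell)}\nabla^i\cdot\nabla^jU-\tfrac12\sgn a(\ell)\,\nabla^j\cdot\nabla^jU.
\]
It is bounded by $C\varepsilon^{-2}$. Theorems \ref{t.ibp} and \ref{t.loop} give $\int\varphi(T_j^\ell-T_j^{\ell'})\approx0$. If $J$ is balanced, then $\sum_JV_j=0$, and with Eq. (\ref{e.bal}) this gives $\sum_JT_j^\ell=\sum_JP_j^\ell$. Hence $\int\varphi\sum_JT_j^\ell\approx0$.

Apply these estimates to the $O(\varepsilon^{-2})$ sines and cosines of frequency $|k|\le\varepsilon^{-1}$. On an overwhelming event the corresponding Fourier coefficients are $O((1+|k|)\varepsilon^\theta)$. The other frequencies contribute $O(\varepsilon^3\varepsilon^{-2})$ to the $H^{-3}$ norm. Therefore, on an overwhelming event,
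\begin{equation}\label{e.cauchy}
\|T_j^\ell-T_j^{\ell'}\|_{H^{-3}}+\Big\|\sum_{i\in J}T_i^\ell\Big\|_{H^{-3}}\le C\varepsilon^\theta\qquad\text{whenever }\|R\|_{C^\beta}\le\varepsilon^{-\kappa}.
\end{equation}

Fix a triangle with a vertex at $0$ which otherwise lies in the open tangent cone of $S_1$, and let $\ell^{(k)}$ be its boundary scaled by $2^{-k}$. After enlarging $\Lambda$, this is an $\varepsilon$-probe whenever $k$ is large and $2^{-k-1}\le\varepsilon\le2^{-k+1}$. So Eq. (\ref{e.cauchy}) compares $\ell^{(k)}$ with $\ell^{(k+1)}$, and it compares any $\varepsilon$-probe with some $\ell^{(k)}$.

Fix $M$ and use the coupling of Definition \ref{d.class}. By the Borel--Cantelli lemma, the following holds outside an event of probability $\pi(M)$: the $T_j^{\ell^{(k)}}$ converge in $H^{-3}$ to a limit $T_j$, we have $\sum_JT_j=0$, and $\|T_j^{\ell_m}-T_j\|_{H^{-3}}=O(\varepsilon_m^\theta)$. These assertions involve only the orbit of $A$. Since $M$ is arbitrary, they hold almost surely. Define
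\[
\DD_jU:=T_j+\sum_{i<j}\nabla^i\cdot\nabla^jU+\tfrac12\nabla^j\cdot\nabla^jU.
\]
For either kind of probe pushing $e_j$ we have $\delta_j^\ell U-\DD_jU=T_j^\ell-T_j$. (When $j=1$ and $r(\ell)=n$, use Eq. (\ref{e.bal}) for the full set.) This proves item (1).

Now sum $\DD_jU$ over $j\in J$. The terms with both indices in $J$ add up to $\frac12\sum_{i,j\in J}\nabla^i\cdot\nabla^jU=0$, which leaves Eq. (\ref{e.main}). At a simple crossing, with $J=\{2,4\}$, the right side is
\[
\nabla^1\cdot(\nabla^2+\nabla^4)U+\nabla^3\cdot\nabla^4U=-\nabla^3\cdot\nabla^2U=\nabla^1\cdot\nabla^2U.
\]

For item (3) use the coupling with $M=\varepsilon^{-\kappa}$. Then Eq. (\ref{e.cauchy}) holds for $A$ on an overwhelming event, and elsewhere its left side is $O(\varepsilon^{-2})$. So the left side is $O(\varepsilon^\theta)$ in every $L^p$. Summing over the dyadic scales below $\varepsilon$ finishes the proof. \qed

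\section{A heuristic explanation}\label{s.3}

This section is not used in the proofs. Formally the area derivative is $-\langle V_j(\omega_z),F^A(z)\rangle$. The curvature is as rough as white noise, and $z\mapsto V_j(\omega_z)$ is as rough as Brownian motion. Their product therefore depends on the side from which $z$ is approached. The same happens for the forward and backward stochastic integrals, whose difference is a quadratic covariation \cite{RV}. Here each sector gives its own integral, and the covariation produced by crossing $e_i$ is $\nabla^i\cdot\nabla^jU$. Equation (\ref{e.main}) is a combination in which the integrals cancel and only covariations remain. A covariation is an almost sure quantity and is unaffected by a smoother drift, which suggests that $R$ should play no role.

To make this precise we split the left side of Theorem \ref{t.ibp} into a Skorokhod integral and a trace, as in \cite{NP}. The difficulty is that $R$ need not be adapted, or differentiable as a function of $\Psi$. We must therefore show that the Skorokhod integral is small for all $R$ simultaneously.

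\section{Pathwise integration by parts}\label{s.4}

In this section and the next, fix $\theta\in(0,\beta-\frac12)$ and choose $\alpha,\rho$ with
\[
\alpha>\tfrac12,\qquad\theta<\rho<\beta-\alpha.
\]
Constants denoted by $C$, or implicit in $\lesssim$, may depend on these exponents and on $K,\G,U,\Lambda$. They do not depend on $\varepsilon$, $\kappa$, $\varphi$ or the probes.

\subsection{Line integrals along translated arcs}

Let $E$ be the Hilbert space of paths in $H^\alpha([0,1];\kk^\G)$ which start at $0$, and let $\BB_t:=C^t(\T;E)$. For a one form $u$ put
\[
X^u_z(s):=\Big\{\int_{z+e|_{[0,s]}}u\Big\}_{e\in\G}.
\]
Let $H$ be the Cameron--Martin space of $\Psi$, that is, the one forms of mean zero with norm $\|u\|_H=\|\nabla u\|_{L^2}$. Let $\Pi_N$ be the projection onto frequencies $|k|\le N$, and let $\Psi_N=\Pi_N\Psi$.

\begin{lemma}\label{l.line}
Let $0<t<1-\alpha$.
\begin{enumerate}
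\item $X^{\Psi_N}$ converges to a limit $X^\Psi$ in $L^p(\mathbb P;\BB_t)$ for every $p<\infty$.
\item $\|X^u\|_{\BB_t}\lesssim\|u\|_H$ for $u\in H$, and $\|X^R\|_{\BB_t}\lesssim\|R\|_{C^\beta}$.
\item There are $c\in(0,1)$, $C_0\geq1$, and a fixed sequence $\mathsf x_m$ in the unit ball of $\BB_\rho$, such that every $R\in C^\beta$ has an expansion
\[
X^R=\sum_mb_m\mathsf x_m\qquad\text{with}\qquad\sum_mm^c|b_m|\le C_0\|R\|_{C^\beta}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
For an arc $\gamma$ and $k\in\Z^2$ let $\gamma_k(s):=\int_0^se^{2\pi ik\cdot\gamma}\,d\gamma$. By Poisson summation,
\[
\mathcal K_N(x):=\sum_ke^{-|k|^2/N^2}e^{2\pi ik\cdot x}=\pi N^2\sum_{l\in\Z^2}e^{-\pi^2N^2|x-l|^2}.
\]
For $N\ge1$ we have $\mathcal K_N\lesssim N^2$. Since $\gamma$ is bi-Lipschitz, we also have $\int_0^1\mathcal K_N(x-\gamma(r))\,dr\lesssim N$ uniformly in $x$. Thus for $s<s'$,
\begin{align*}
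\sum_{|k|\le N}|\gamma_k(s')-\gamma_k(s)|^2&\lesssim\iint_{[s,s']^2}\mathcal K_N(\gamma(r)-\gamma(r'))\,dr\,dr'\\
&\lesssim\min\big(N^2|s'-s|^2,\ N|s'-s|\big).
\end{align*}
Integrating against $|s'-s|^{-1-2\alpha}ds\,ds'$ gives $\sum_{|k|\le N}\|\gamma_k\|_{H^\alpha}^2\lesssim N^{2\alpha}$. Translation by $z$ multiplies $\gamma_k$ by $e^{2\pi ik\cdot z}$, so $\|X^{u_m}\|_{\BB_t}\lesssim\lambda_m^t\sum_{\gamma\in\G}\|\gamma_{k_m}\|_{H^\alpha}$. Summing over dyadic $N$, we obtain
\begin{equation}\label{e.sum}
\sum_m\lambda_m^{-2\nu}\|X^{u_m}\|_{\BB_t}^2<\infty\qquad\text{whenever }\nu>t+\alpha.
\end{equation}

Use this with $\nu=1$ and an exponent $t'\in(t,1-\alpha)$. It shows that the tails of the series for $X^\Psi_z$ have $L^2(\mathbb P;E)$ norm $o(1)$, and that their increments in $z$ have norm $o(1)|z-z'|^{t'}$. The equivalence of Gaussian moments and Kolmogorov's criterion give item (1).

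The first bound in item (2) follows from Eq. (\ref{e.sum}) and the Cauchy--Schwarz inequality. The second holds because the Lipschitz norm of $X^R_z-X^R_{z'}$ is $O(\|R\|_{C^\beta}|z-z'|^\beta)$.

For item (3), choose $c$ and $\nu$ with $\rho+\alpha+2c<\nu<\beta$. Let $\mathsf x_m$ be $X^{u_m}$ normalized in $\BB_\rho$ (or zero if $X^{u_m}=0$), and let $b_m=\langle R,u_m\rangle_{L^2}\|X^{u_m}\|_{\BB_\rho}$. Then
\[
\sum_mm^c|b_m|\lesssim\|R\|_{H^\nu}\Big(\sum_m\lambda_m^{-2(\nu-2c)}\|X^{u_m}\|^2_{\BB_\rho}\Big)^{1/2}\lesssim\|R\|_{C^\beta}.
\]
The sum of the series is $X^R$, as one sees by mollifying $R$.
\end{proof}

We also need H\"older norms along the curves. Let $Y^u_z(s):=\int_{z+\ell|_{[0,s]}}u$. The kernel $G$ has a logarithmic singularity. Hence the integral of $\Psi$ over a piece of length $d$ of an edge or a probe has variance $O(d^2(1+|\log d|))$. By Kolmogorov's criterion and stationarity, for all $p<\infty$,
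\begin{equation}\label{e.holder}
\E\int_\T\|X_z^\Psi\|_{C^\alpha}^p\,dz\le C_p,\qquad\E\int_\T\|Y_z^\Psi\|_{C^\alpha}^p\,dz\le C_p\,\varepsilon^p|\log\varepsilon|^{p/2}.
\end{equation}

\subsection{The Skorokhod integral for a fixed remainder}

The next lemma is a standard consequence of the Gaussian change of variables formula; see \cite{Ramer,UZ}.

\begin{lemma}\label{l.gauss}
Let $Z:\R^d\to\R^d$ be locally Lipschitz, with $|Z|\le\frac12$ and $\|DZ\|_{HS}\le\frac12$ almost everywhere. Put $Z^*(x):=x\cdot Z(x)-\operatorname{div}Z(x)$. Then $\E e^{|Z^*|}\le3$ under the standard Gaussian measure.
\end{lemma}

\begin{proof}
The map $x\mapsto x+Z(x)$ is a bi-Lipschitz bijection, so
\[
1=\E\big[e^{-x\cdot Z-|Z|^2/2}\det(I+DZ)\big].
\]
Since $|\operatorname{Tr}(DZ)^m|\le2^{-m}$ for $m\ge2$, we have $\log\det(I+DZ)\ge\operatorname{div}Z-\frac14$. Hence $\E e^{-Z^*}\le e^{3/8}<\frac32$. The same applies to $-Z$.
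\end{proof}

Define a function and a real one form by
\[
q:=\frac{1_{Q_\ell}}{|Q_\ell|}-\frac{1_{Q_{\ell'}}}{|Q_{\ell'}|},\qquad\eta:=(\partial_2Gq)\,dx_1-(\partial_1Gq)\,dx_2.
\]
Then $\curl\eta=q$ and $\operatorname{div}\eta=0$. This is a Coulomb gauge version of the perturbation used in \cite[Example 3.5]{Driver}. The function $q$ has mean zero, is $O(\varepsilon^{-2})$, and is supported within $O(\varepsilon)$ of $0$. With $|x|$ the distance to $0$ in $\T$, the bounds $|\nabla G(x)|\lesssim|x|^{-1}$ and $|\nabla^2G(x)|\lesssim|x|^{-2}$ show that $\eta$ is continuous and
\begin{equation}\label{e.eta}
|\eta(x)|\lesssim\frac{\varepsilon}{(\varepsilon+|x|)^2}.
\end{equation}

Write $\eta_z=\eta(\cdot-z)$ and $q_z=q(\cdot-z)$. For $u\in H$,
\begin{equation}\label{e.wiener}
\langle u,\eta_z\xi\rangle_H=\int_\T\langle\curl u,\xi\rangle\,q_z\,dx.
\end{equation}
If $\mathcal H$ is any Hilbert space and $g\in C^\rho(\T;\mathcal H)$, then
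\begin{equation}\label{e.gain}
\Big\|\nabla\int_\T g(z)\eta_z\,dz\Big\|_{L^2}=\Big\|\int_\T g(z)q_z\,dz\Big\|_{L^2}\lesssim\varepsilon^\rho\|g\|_{C^\rho(\T;\mathcal H)}.
\end{equation}
The equality uses $\operatorname{div}\eta=0$. The inequality uses $\int q=0$ and $\int|q|\le2$.

Let $v:E\to\kk$ be the map which solves Eq. (\ref{e.ode}) on each edge and then applies $V_j$, and let $v_\xi=\langle v,\xi\rangle$. By Lemma \ref{l.young}, $v$ is smooth and each of its derivatives grows at most polynomially. For $y\in\BB_\rho$ define
\[
F(y):=\int_\T\varphi(z)\Big[\big\langle v(X^\Psi_z+y_z),(f_\ell-f_{\ell'})(z)\big\rangle-\sum_\xi Dv_\xi(X^\Psi_z+y_z)[X_0^{\eta\xi}]\Big]dz.
\]
This is a random smooth function on $\BB_\rho$.

\begin{lemma}\label{l.fixed}
For each $m\ge0$ there is a constant $C_m$ with the following property. Let $L\ge1$, and let $y,y^1,\dots,y^m\in\BB_\rho$ be non-random, with $\|y\|\le L$ and $\|y^i\|\le1$. Then for all $t>0$,
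\[
\mathbb P\Big(\|X^\Psi\|_{\BB_\rho}<L,\ \ |D^mF(y)[y^1,\dots,y^m]|>t\,C_mL^{C_m}\varepsilon^\rho\Big)\le3e^{-t}.
\]
\end{lemma}

\begin{proof}
Let $\chi:[0,\infty)\to[0,1]$ be Lipschitz, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. For $u\in H$ put
\begin{align*}
w(u,z)&:=\varphi(z)\,D^mv(X_z^u+y_z)[y^1_z,\dots,y^m_z]\in\kk,\\
Z(u)&:=\chi\big(\|X^u\|_{\BB_\rho}/L\big)\int_\T w(u,z)\,\eta_z\,dz\in H.
\end{align*}
The derivative of $w$ in the direction $u'\in H$ is
\[
D_uw(u,z)[u']=\varphi(z)\,D^{m+1}v(X_z^u+y_z)[y^1_z,\dots,y^m_z,X_z^{u'}].
\]
Suppose that $\|X^u\|_{\BB_\rho}\le2L$. By Lemma \ref{l.line}(2), the norm of $w(u,\cdot)$ in $C^\rho(\T;\kk)$ and the norm of $D_uw(u,\cdot)$ in $C^\rho(\T;H^*\otimes\kk)$ are at most $CL^C$. Here the operator and Hilbert--Schmidt norms are equivalent because $\kk$ has finite dimension. The same lemma shows that the cutoff is Lipschitz on $H$, uniformly in $L$. Its derivative contributes a term of rank one to $DZ$.

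Let $Z_N$ be the restriction of $\Pi_NZ$ to $\Pi_NH$. Equation (\ref{e.gain}), with $\mathcal H=\kk$ and with $\mathcal H=H^*\otimes\kk$, gives
\[
|Z_N|+\|DZ_N\|_{HS}\le\tfrac12C_mL^{C_m}\varepsilon^\rho
\]
almost everywhere, for a constant $C_m$ independent of $N$. Since $\Psi_N$ is a standard Gaussian vector in $\Pi_NH$, Lemma \ref{l.gauss} yields
\[
\E\exp\big(|Z_N^*(\Psi_N)|/(C_mL^{C_m}\varepsilon^\rho)\big)\le3.
\]
Where $\|X^{\Psi_N}\|_{\BB_\rho}<L$ the cutoff is locally equal to $1$, and by Eq. (\ref{e.wiener}),
\[
Z_N^*(\Psi_N)=\int_\T\Big[\big\langle w(\Psi_N,z),(\Pi_Nf)(q_z)\big\rangle-\sum_\xi\big\langle D_uw(\Psi_N,z)[\Pi_N\eta_z\xi],\xi\big\rangle\Big]dz.
\]
We have $f(q_z)=(f_\ell-f_{\ell'})(z)$ and $X_z^{\Pi_N\eta_z\xi}=X_0^{\Pi_N\eta\xi}\to X_0^{\eta\xi}$ in $E$. By Lemma \ref{l.line}(1), the right side converges to $D^mF(y)[y^1,\dots,y^m]$ almost surely along a subsequence. Fatou's lemma and Markov's inequality complete the proof.
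\end{proof}

\subsection{All remainders at once}

\begin{proposition}\label{p.uniform}
If $\kappa>0$ is small enough, then on an overwhelming event $|F(X^R)|\le\frac12\varepsilon^\theta$ for all $R$ with $\|R\|_{C^\beta}\le\varepsilon^{-\kappa}$.
\end{proposition}

\begin{proof}
We use a net for the first few coefficients of $X^R$ and a Taylor expansion for the others. With $c$ and $C_0$ from Lemma \ref{l.line}(3), set
\[
d=\frac{\rho-\theta}{3},\quad m_0=\Big\lceil\frac2{cd}\Big\rceil,\quad m_1=\lceil\varepsilon^{-d}\rceil,\quad m_2=\lceil\varepsilon^{-2/c}\rceil,\quad L=C_0\varepsilon^{-\kappa}.
\]
Note that $m_0$ does not depend on $\varepsilon$ or $\kappa$. The event
\[
\|X^\Psi\|_{\BB_\rho}<L,\qquad\int_\T|f_\ell-f_{\ell'}|\,dz\le L\varepsilon^{-1}
\]
is overwhelming. Also $\|X_0^{\eta\xi}\|_E\lesssim\|q\|_{L^2}\lesssim\varepsilon^{-1}$. So on this event we have the crude bound
\begin{equation}\label{e.crude}
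\|D^mF(y)\|\le CL^C\varepsilon^{-1}\qquad\text{for all }\|y\|_{\BB_\rho}\le L\text{ and }m\le m_0+1.
\end{equation}

Let $\mathcal N$ be the set of sums $\sum_{i\le m_1}b_i\mathsf x_i$ with $b_i\in(\varepsilon^2/m_1)\Z$ and $\sum|b_i|\le L$. Consider the random variables
\[
D^mF(y^0)[\mathsf x_{i_1},\dots,\mathsf x_{i_m}],\qquad y^0\in\mathcal N,\quad m\le m_0,\quad i_1,\dots,i_m\le m_2.
\]
For $\kappa\le1$ there are at most $\exp(C\varepsilon^{-d}|\log\varepsilon|)$ of them. By Lemma \ref{l.fixed} with $t=\varepsilon^{-2d}$, on an overwhelming event they are all bounded by $CL^C\varepsilon^{\rho-2d}$.

Now let $\|R\|_{C^\beta}\le\varepsilon^{-\kappa}$, so that $X^R=\sum b_i\mathsf x_i$ with $\sum i^c|b_i|\le L$. Round $b_1,\dots,b_{m_1}$ towards zero to obtain $y^0\in\mathcal N$, and let $y^1=\sum_{m_1<i\le m_2}b_i\mathsf x_i$. Then
\[
\|y^1\|_{\BB_\rho}\le L\varepsilon^{cd},\qquad\|X^R-y^0-y^1\|_{\BB_\rho}\le2L\varepsilon^2.
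\]
By Eq. (\ref{e.crude}) and Taylor's formula,
\[
F(X^R)=\sum_{m\le m_0}\frac1{m!}D^mF(y^0)[y^1,\dots,y^1]+O(L^C\varepsilon).
\]
Expand each term multilinearly and use $\sum|b_i|\le L$. This gives $|F(X^R)|\le CL^C\varepsilon^{\theta+d}$. Since $C$ does not depend on $\kappa$, any sufficiently small $\kappa$ has the required property.
\end{proof}

\subsection{Proof of Theorem \ref{t.ibp}}

Let $A=\Psi+R$ and $L=C_0\varepsilon^{-\kappa}$. The first term of $F(X^R)$ is the left side of the theorem. By Proposition \ref{p.uniform}, it remains to compute the second term. Lemma \ref{l.young}(1) gives
\[
Dv_\xi(X_z^A)[X_0^{\eta\xi}]=-\sum_{e\in\G}\big(\nabla^e_{\zeta_e}\nabla^j_\xi U\big)(\omega_z),\qquad\zeta_e:=\int_0^1\eta(\dot e(s))\Ad_{h_s^{-1}}\xi\,ds,
\]
where $h$ is parallel translation along $z+e$.

By Assumption \ref{a.1} and Eq. (\ref{e.eta}), $\zeta_e=O(\varepsilon)$ unless $e$ is one of the $e_i$, and $|\eta(\dot e_i(s))|\lesssim\varepsilon(\varepsilon+s)^{-2}$. Put $c_i:=\int_{e_i}\eta$. By Lemma \ref{l.young}(2),
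\[
|\zeta_{e_i}-c_i\xi|\lesssim\|X_z^A\|_{C^\alpha}\int_0^1\frac{\varepsilon s^\alpha\,ds}{(\varepsilon+s)^2}\lesssim\varepsilon^\alpha\|X_z^A\|_{C^\alpha}.
\]
By Eq. (\ref{e.holder}), the integral of this error over $z$ is $O(L\varepsilon^\alpha)$ on an overwhelming event which does not depend on $R$.

Apply Stokes' theorem to $\eta$ on $S_i$. The circular part of $\partial S_i$ and the parts of the edges outside the disc contribute $O(\varepsilon)$. Hence
\[
c_i-c_{i+1}=\int_{S_i}q\,dx+O(\varepsilon)=1_{i=r(\ell)}-1_{i=r(\ell')}+O(\varepsilon),
\]
and so $c_i=c_n+1_{i\le r(\ell)}-1_{i\le r(\ell')}+O(\varepsilon)$. After summing over $\xi$, the common term $c_n$ drops out by Eq. (\ref{e.bal}). Thus $\int\varphi\sum_\xi Dv_\xi(X_z^A)[X_0^{\eta\xi}]\,dz$ equals the right side of the theorem up to $O(L\varepsilon^\alpha)$. Since $\alpha>\theta$, this is enough. \qed

\section{Expansion around small loops}\label{s.5}

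\subsection{The terms of second order}

Let $A=\Psi+R$ with $\|R\|_{C^\beta}\le L:=\varepsilon^{-\kappa}$. Write $a=a(\ell)$, and let $\ell^1,\ell^2$ be the coordinates of $\ell$. Stokes' theorem gives $Y_z^\Psi(1)=af_\ell(z)$. In the Lipschitz norm in $s$,
\begin{equation}\label{e.freeze}
Y_z^R(s)=\sum_\mu R_\mu(z)\ell^\mu(s)+O(L\varepsilon^{1+\beta}),
\end{equation}
and in particular $Y_z^R(1)=O(L\varepsilon^{1+\beta})$. Define
\[
\bar R_\ell(z):=\frac{Y_z^R(1)}a,\qquad B_\ell^\mu(z):=\frac1a\int_0^1\ell^\mu\,dY_z^\Psi,\qquad\Gamma_\ell(z):=\frac1{2a}\int_0^1[Y_z^\Psi,dY_z^\Psi],
\]
and
\[
N_\ell:=\bar R_\ell+[R_1,R_2]+\sum_\mu[R_\mu,B_\ell^\mu]+\Gamma_\ell,\qquad W_\ell:=a\,f_\ell\otimes f_\ell-\sgn a\sum_\xi\xi\otimes\xi.
\]

\begin{lemma}\label{l.expand}
On an overwhelming event, for all such $R$,
\[
\Big\|P_j^\ell+\langle V_j,N_\ell\rangle-\frac12\sum_{\xi,\xi'}\langle W_\ell,\xi\otimes\xi'\rangle\nabla^j_\xi\nabla^j_{\xi'}U\Big\|_{L^1(\T)}\lesssim L^3\varepsilon^\beta.
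\]
\end{lemma}

\begin{proof}
By Eq. (\ref{e.holder}) the event $\int\|Y_z^\Psi\|_{C^\alpha}^3\,dz\le(L\varepsilon)^3$ is overwhelming. We work on it and measure errors in $L^1(\T)$. With $Y=Y_z^A$, Lemma \ref{l.young}(3) gives
\[
\delta_j^\ell U=-\frac1a\Big\langle V_j,\ Y(1)+\frac12\int_0^1[Y,dY]\Big\rangle+\frac1{2a}\nabla^j_{Y(1)}\nabla^j_{Y(1)}U+O(L^3\varepsilon).
\]
In the linear term, $Y(1)/a=f_\ell+\bar R_\ell$. In the two quadratic terms, replace $Y^R$ by the main term of Eq. (\ref{e.freeze}). By Young's inequality this costs $O(L^2\varepsilon^\beta)$. The second derivative term becomes $\frac a2\nabla^j_{f_\ell}\nabla^j_{f_\ell}U$. For the bracket, use $\frac12\int(\ell^1d\ell^2-\ell^2d\ell^1)=a$ and
\[
\int_0^1[Y^\Psi,R_\mu]\,d\ell^\mu=\int_0^1\ell^\mu\,[R_\mu,dY^\Psi],
\]
which follows from $\ell(0)=\ell(1)=0$. Then $\frac1{2a}\int[Y,dY]$ becomes $N_\ell-\bar R_\ell$, and the lemma follows from the definition of $P_j^\ell$.
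\end{proof}

Put $\tau:=\rho+1-\beta$, so that $\rho<\tau<1-\alpha$, and fix $\rho'\in(\theta,\rho)$.

\begin{lemma}\label{l.chaos}
We have $\|\bar R_\ell-\bar R_{\ell'}\|_{H^{-\tau}}\lesssim\varepsilon^{\rho'}\|R\|_{C^\beta}$. Each of $B_\ell^\mu-B_{\ell'}^\mu$, $\Gamma_\ell-\Gamma_{\ell'}$ and $W_\ell$ is $O(\varepsilon^\rho)$ in $L^p(\mathbb P;H^{-\tau})$ for every $p<\infty$.
\end{lemma}

\begin{proof}
We use one observation three times. Suppose that a signed measure has mass zero, total variation $O(1)$, and support within $O(\varepsilon)$ of the origin. Then its Fourier transform at $k$ is $O((\varepsilon|k|)^t)$ for every $t\in[0,1]$.

First, $(\bar R_\ell-\bar R_{\ell'})(z)=(\curl R)(q_z)$. Its $H^{-\tau}$ norm is therefore $O(\varepsilon^{\rho'}\|R\|_{H^{1+\rho'-\tau}})$, and $1+\rho'-\tau<\beta$.

The other three fields are Hilbert space valued polynomials of degree at most two in $\Psi$. By hypercontractivity it suffices to take $p=2$. By Fatou's lemma we may compute with $\Psi_N$, provided that the bounds are uniform in $N$.

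We have $B_\ell^\mu(z)=\sum_\nu\int\Psi_\nu(z+\ell)\,a^{-1}\ell^\mu d\ell^\nu$. The measure $a^{-1}\ell^\mu d\ell^\nu$ has total variation $O(1)$. Its mass is $1$, $-1$ or $0$ according as $\mu<\nu$, $\mu>\nu$ or $\mu=\nu$, whatever the probe. So the Fourier coefficient of $B_\ell^\mu-B_{\ell'}^\mu$ at $k\ne0$ has second moment $O(\varepsilon^{2\rho}|k|^{2\rho-2})$. This is summable against $|k|^{-2\tau}$.

Similarly, $\Gamma_\ell(z)$ is the sum over $\mu,\nu$ of the integral of $[\Psi_\mu(z+\ell(s)),\Psi_\nu(z+\ell(s'))]$ against $(2a)^{-1}1_{s<s'}\,d\ell^\mu(s)\,d\ell^\nu(s')$. The image of this measure in $\R^4$ again has total variation $O(1)$ and a mass which does not depend on the probe. The bracket has mean zero because $[\xi,\xi]=0$. By Wick's formula, the Fourier coefficient of $\Gamma_\ell-\Gamma_{\ell'}$ at $k$ has second moment at most
\[
C\varepsilon^{2\rho}\sum_{\substack{k'+k''=k\\k',k''\neq0}}\frac{(|k'|+|k''|)^{2\rho}}{|k'|^2|k''|^2}\lesssim\varepsilon^{2\rho}(1+|k|)^{2\rho-2}\log(2+|k|).
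\]
This is summable against $(1+|k|)^{-2\tau}$.

Finally, the covariance of $f_\ell(z)$ and $f_\ell(z')$ is the identity of $\kk$ times $|(z+Q_\ell)\cap(z'+Q_\ell)|/a^2-1$. So $\E W_\ell=O(\varepsilon^2)$, and the covariance of $W_\ell(z)$ and $W_\ell(z')$ is $O(1_{|z-z'|\le C\varepsilon}+\varepsilon^4)$. It follows that $\E|\widehat W_\ell(k)|^2\lesssim\varepsilon^2$ and $\sum_k\E|\widehat W_\ell(k)|^2\lesssim1$. Using the first bound for $|k|\le\varepsilon^{-1}$ and the second for the other $k$, we get $\E\|W_\ell\|_{H^{-\tau}}^2\lesssim\varepsilon^{2\tau}$.
\end{proof}

\subsection{Proof of Theorem \ref{t.loop}}

Choose $t\in(\tau,1-\alpha)$, and note that $t<\frac12<\beta$. By Lemma \ref{l.line}, on an overwhelming event $\|X^A\|_{\BB_t}\lesssim L$ for all $R$ under consideration. By Lemma \ref{l.young}(1), the functions
\[
\varphi V_j,\qquad\varphi\,V_j\otimes R_\mu,\qquad\varphi\,\nabla^j_\xi\nabla^j_{\xi'}U
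\]
then have norm at most $CL^C$ in $C^t(\T)$, and hence in $H^\tau(\T)$. On a further overwhelming event, the four fields in Lemma \ref{l.chaos}, and $W_{\ell'}$, have $H^{-\tau}$ norm $O(L\varepsilon^{\rho'})$.

Integrate Lemma \ref{l.expand} against $\varphi$ and use the duality of $H^\tau$ and $H^{-\tau}$. This gives
\[
\int_\T\varphi P_j^\ell\,dz=-\int_\T\varphi\,\langle V_j,N_\ell\rangle\,dz+O(L^C\varepsilon^{\rho'}).
\]
The main term vanishes when summed over a balanced set. In $N_\ell-N_{\ell'}$ the term $[R_1,R_2]$ cancels, so the same duality gives $\int\varphi\langle V_j,N_\ell-N_{\ell'}\rangle\,dz=O(L^C\varepsilon^{\rho'})$. Since $\rho'>\theta$, both assertions follow by taking $\kappa$ small. \qed

\section{Examples and counterexamples}\label{s.6}

\subsection{Proof of Corollary \ref{c.YM}}

We use the decomposition theorem of Chevyrev and Shen \cite{CS}. For any compact connected group, the Yang--Mills measure on the trivial bundle over $\T$ is the law of the gauge orbit of $\Psi+R$, where $\Psi$ is a free field and $\|R\|_{C^\beta}$ has moments of all orders for every $\beta<1$. This proves the assertion on $\T$.

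On the plane, fix a smooth compactly supported cutoff in $z$. A dilation changes the Yang--Mills measure only by rescaling the inner product on $\kk$, and it multiplies $\delta_j^\ell U$ and $\nabla^i\cdot\nabla^jU$ by the same factor. We may therefore assume that all the translated arcs and probes lie in a disc $O$ of radius $\frac14$, which we embed in $\T$.

Write $\kk=[\kk,\kk]\oplus\mathfrak z$, where $\mathfrak z$ is the center, and let $K'$ be the compact simply connected group with Lie algebra $[\kk,\kk]$. Let $A'$ be the Chevyrev--Shen representative for $K'$. Independently, let $A''=\Psi''+\zeta\vartheta$. Here $\Psi''$ is a $\mathfrak z$-valued free field, $\zeta$ is an independent standard Gaussian vector in $\mathfrak z$, and $\vartheta$ is a smooth one form with $\curl\vartheta=1$ near $O$. Then $A=A'+A''$ is strongly of class $\beta$ for all $\beta<1$.

On $O$, $\curl A''$ is a white noise, so $A''$ is the planar Abelian field. By Sengupta's formula \cite{Sen}, the law of the gauge invariant functions of $A'$ in $O$ has a density with respect to the planar law. The density is proportional to
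\[
\int_{K'\times K'}p_{1-|O|}\big(\pt(\partial O)^{-1}xyx^{-1}y^{-1}\big)\,dx\,dy,
\]
where $p_t$ is the heat kernel on $K'$. This lies between two positive constants. Hence the planar Yang--Mills field in $O$ is obtained from $A$ by a bounded change of density, which preserves all three items of Theorem \ref{t.main}.

For an embedded planar graph, take probes which deform $e_j$. By the formulas of \cite{Driver89}, see \cite[Theorem 2.14]{Driver}, $\E[U]$ is a smooth function of the areas of the bounded faces. So $\E[\delta_j^\ell U(z)]$ does not depend on $z$ and tends to $(\partial/\partial t_j-\partial/\partial t_{j-1})\E[U]$, where the derivative for an unbounded face is omitted. By item (3) this limit is $\E[\DD_jU]$, and Eq. (\ref{e.MM}) follows. \qed

\subsection{Proof of Corollary \ref{c.YMH}}\label{s.YMH}

We use the following two facts.
\begin{enumerate}
\item[(a)] The stochastic Yang--Mills--Higgs flow is a globally defined Markov process on gauge orbits, and it has a unique invariant probability measure $\mu_{\mathrm{YMH}}$. This is the main theorem of \cite{BCHZ}.
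\item[(b)] The process is built from the local solution theory of \cite{CCHS2,CCHS3}; see also \cite{BCHZ}. From any representative of the initial orbit, and up to an almost surely positive time $T$, it is the orbit of the renormalized solution $\Theta=(A,\Phi)$ of an equation of the form
\[
\partial_t\Theta=\Delta\Theta+\mathsf B(\Theta,\partial\Theta)+\mathsf P(\Theta)+\dot W.
\]
Here $\mathsf B$ is bilinear, $\mathsf P$ is a cubic polynomial, and $\dot W$ is a constant multiple of space-time white noise. The solution is the reconstruction of the fixed point given by \cite[Theorem 7.8]{Hairer}.
\end{enumerate}
Let $\Psi(t)$ be the gauge component of the stationary solution of the linear equation $\partial_t\Theta=\Delta\Theta+\dot W$, with the zero mode removed. Our normalization of the inner product means precisely that $\Psi(t)$ is a free field for each $t$. The idea of reading a decomposition of the invariant measure off the dynamics is taken from \cite{CS}.

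Give the noise symbol $\Xi$ the degree $-2-\kappa_1$, where $\kappa_1>0$ is small and $1-2\kappa_1>\beta$. Subtract the abstract heat integral of $\Xi$ from the fixed point. The noise is additive, so what remains takes values in the sector spanned by the polynomials and the heat integrals of symbols other than $\Xi$. Among the latter, the lowest degree comes from the bilinear term and is $(-\kappa_1)+(-1-\kappa_1)+2>\beta$. By \cite[Proposition 3.28]{Hairer} the reconstruction is locally $\beta$-H\"older at positive times. The initial data and the zero mode contribute terms which are smooth in space. Thus
\[
A(t)-\Psi(t)\in C^\beta(\T)\qquad\text{for }0<t<T.
\]

Start from a measurable representative of an orbit with law $\mu_{\mathrm{YMH}}$. By (a) the orbit at a fixed time $t$ has the same law. It is coupled with $\Psi(t)$ as Definition \ref{d.class} requires, outside the event
\begin{equation}\label{e.bad}
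\{T\le t\}\cup\{T>t,\ \|A(t)-\Psi(t)\|_{C^\beta}>M\}.
\end{equation}
The probability of this event tends to zero when first $M\to\infty$ and then $t\to0$. So the connection is of class $\beta$.

The dynamics commute with translations, so $\mu_{\mathrm{YMH}}$ is translation invariant by uniqueness. Conditional expectation given $\mathcal I$ is therefore the average over translates. Equation (\ref{e.YMH}) is items (1) and (2) of Theorem \ref{t.main} tested against the constant function $1$.

Finally assume the moment bound, and choose a representative whose norm is within $1$ of the infimum. Let $\mathsf n$ be $1$ plus the $C^{-\kappa_0}$ norms of $\Theta(0)$ and $\Psi(0)$ plus the norms of the renormalized model and the linear solution on a unit time interval. Then $\mathsf n$ has moments of all orders. The estimates in the fixed point argument are polynomial in these norms and gain a positive power of the time. Hence $T>(C\mathsf n)^{-C}$, and $\|A(t)-\Psi(t)\|_{C^\beta}\le(C\mathsf n/t)^C$ for $t\le(C\mathsf n)^{-C}$. With $t=M^{-1/(2C)}$, the event (\ref{e.bad}) forces $C\mathsf n$ to exceed a fixed positive power of $M$. Its probability is then $O(M^{-p})$ for all $p$. So item (3) applies, and we may take expectations in Eq. (\ref{e.YMH}). \qed

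\subsection{Proof of Proposition \ref{p.sharp}}

Take $\kk=i\R$ with $|i|=1$. Let $e_1,\dots,e_4$ be the segments of length $\frac12$ which leave $0$ along the four half axes, starting with the positive $x_1$-axis. Let
\[
U=\omega(e_1)\omega(e_3)^{-1}\omega(e_2)\omega(e_4)^{-1}.
\]
This is gauge invariant on $\T$, and $\nabla^1\cdot\nabla^2U=-U$. Let $\ell$ run counter-clockwise around $Q=[0,\varepsilon]^2$, and let $\ell'$ run clockwise around $Q-(0,\varepsilon)$. Write $U_z=U(\omega_z)$, $z^+=z+(0,\varepsilon)$ and $\mathsf h_z=\pt^A(z+\ell)$. A change of variables in the term $\delta_4^{\ell'}U$ gives
\begin{equation}\label{e.defect}
\mathcal E_\varepsilon=\varepsilon^{-2}\int_\T(U_z-U_{z^+})\,\mathsf h_z\,dz+\int_\T U_z\,dz.
\end{equation}

(1) Let $R=ig(x_2)\,dx_1$, where $g(y)=\frac14\sum_{m\ge0}2^{-m/2}\cos(2\pi2^my)$, and put $d(y)=g(y+\varepsilon)-g(y)$. Then $|g|\le1$ and $g\in C^{1/2}$. Parseval's identity gives $\int_0^1d(y)^2dy\gtrsim\varepsilon$.

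Let $w,w_+,w_-$ be the expectations of $U_0$, $U_0\mathsf h_0$ and $U_{0^+}\mathsf h_0$ for the connection $\Psi$. Then $w_\pm\to w>0$, and Theorem \ref{t.main} for $\Psi$ gives $(w_+-w_-)/\varepsilon^2\to-w$. Adding $R$ multiplies $U_z$ by $e^{-ig(z_2)}$ and $\mathsf h_z$ by $e^{i\varepsilon d(z_2)}$. Since $\int_0^1(e^{-ig(y)}-e^{-ig(y+\varepsilon)})\,dy=0$, Eq. (\ref{e.defect}) gives
\begin{align*}
\E\mathcal E_\varepsilon&=\frac{w_-}{\varepsilon^2}\int_0^1\big(e^{-ig(y)}-e^{-ig(y+\varepsilon)}\big)\big(e^{i\varepsilon d(y)}-1\big)\,dy+o(1)\\
&=-\frac w\varepsilon\int_0^1e^{-ig(y)}d(y)^2\,dy+o(1).
\end{align*}
As $\cos g\ge\frac12$, the real part stays below a negative constant.

(2) Let $A=\Psi$, and let $\mathcal F$ be generated by its modes whose frequency lies on a coordinate axis. Then $U_z$ is $\mathcal F$-measurable. It is the product of two independent stationary processes, one in $z_1$ and one in $z_2$. Each has correlation function $e^{-y(1-y)/2}$ for $0\le y\le1$. The Fourier coefficients $s(k)$ of this function are non-negative, and $s(k)\sim(2\pi k)^{-2}$.

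Write $f=i(f^0+f^1)$, where $f^0$ contains the modes on the axes. Given $\mathcal F$, the component of $\mathcal E_\varepsilon$ in the first Wiener chaos of $f^1$ has as its kernel the projection, onto the other modes, of
\[
-i\varepsilon^{-2}\int_\T(U_z-U_{z^+})\,\mathsf m_z\,1_{z+Q}\,dz,\qquad\mathsf m_z=\exp\big(-if^0(z+Q)-\tfrac12\E f^1(Q)^2\big).
\]
Replacing $\mathsf m_z$ by $1$ changes the kernel by $O(\varepsilon)$ in $L^2(\mathbb P\otimes dx)$. After this replacement its expected squared norm is
\[
\sum_{k,k'\ne0}s(k)s(k')\,|1-e^{2\pi i\varepsilon k'}|^2\Big(\frac{\sin\pi\varepsilon k}{\pi\varepsilon k}\Big)^2\Big(\frac{\sin\pi\varepsilon k'}{\pi\varepsilon k'}\Big)^2.
\]
Keep one fixed $k$ with $s(k)>0$ and those $k'$ with $\frac14\le\varepsilon k'\le\frac12$. The sum is then at least a constant times $\varepsilon$, which proves the claim. \qed

\appendix
\section{Parallel translation in Young's sense}\label{s.A}

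\begin{lemma}\label{l.young}
Let $\frac12<\alpha<1$, and let $h$ solve $dh=-dX\,h$, $h_0=I$, for a $\kk$-valued path $X$ with $X_0=0$.
\begin{enumerate}
\item The map $X\mapsto h_1$ is smooth on $H^\alpha$, each of its derivatives is bounded by a polynomial in $\|X\|_{H^\alpha}$, and
\[
Dh_1(X)[Y]=-h_1\int_0^1\Ad_{h_s^{-1}}dY_s.
\]
\item $|h_s-I|\lesssim\|X\|_{C^\alpha}s^\alpha$.
\item If $\psi\in C^3(K)$ and $\mathsf a=\frac12\int_0^1[X,dX]$, then
\[
\big|\psi(h_1)-\psi(I)+\nabla_{X_1+\mathsf a}\psi(I)-\tfrac12\nabla_{X_1}\nabla_{X_1}\psi(I)\big|\lesssim\|\psi\|_{C^3}\|X\|_{C^\alpha}^3.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Put $p=1/\alpha<2$. Both $C^\alpha$ and $H^\alpha$ embed in the continuous paths of finite $p$-variation; for $H^\alpha$ see \cite{FV06}. On that space the linear equation has a unique solution, which is $K$-valued and depends smoothly on $X$; see \cite{FV10} for Young's theory.

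Divide $[0,1]$ into $O(1+\|X\|_{p\text{-var}}^p)$ intervals on which $X$ has small $p$-variation. Since $h$ is unitary, Young's inequality bounds its $p$-variation on each interval by a constant. So $\|h\|_{p\text{-var}}$ grows at most polynomially. Variation of constants gives the formula in item (1), with any final time in place of $1$. Differentiating it repeatedly expresses each derivative as a finite sum of iterated Young integrals, whose integrands are products of entries of $h$ and $h^{-1}$. This proves item (1).

Item (2) follows from Young's inequality when $\|X\|_{C^\alpha}s^\alpha$ is small, and from the boundedness of $K$ otherwise.

If $\|X\|_{C^\alpha}$ is small, iterating the equation gives
\[
h_1=I-X_1+\int_0^1dX_s\,X_s+O(\|X\|_{C^\alpha}^3).
\]
Since $X_1^2=\int(dX\,X+X\,dX)$, it follows that $\log h_1=-X_1-\mathsf a+O(\|X\|^3_{C^\alpha})$. Item (3) is then Taylor's formula for $\psi\circ\exp$. If $\|X\|_{C^\alpha}$ is bounded below, item (3) holds because its left side is $O(\|\psi\|_{C^3}(1+\|X\|_{C^\alpha}^2))$.
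\end{proof}

\end{document}
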